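\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\detp}{\operatorname{det}'}
\newcommand{\detG}{\operatorname{det}_\Gamma}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Approximating $L^2$ determinants]
{Approximating $L^2$ determinants of amenable covering spaces: An entropy approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

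\begin{abstract}
We prove that along any tower under an amenable covering, the failure of the determinants of the Laplacians to converge to the $L^2$ determinants is bounded by the entropy of the integral homology of the covering. For lamplighter groups and their standard towers we prove that there is no failure at all: L\"uck's determinant approximation holds for every matrix. Both results rest on an estimate for small singular values on F\o lner sets. This estimate also shows that determinants and analytic torsion converge along regular exhaustions of bounded geometry, which answers a question of Dodziuk and Mathai.
\end{abstract}

\maketitle

\section*{Introduction}

The $L^2$ Betti numbers of an amenable covering are limits of normalized Betti numbers, both along towers of finite coverings \cite{Lu1} and along regular exhaustions \cite{DM1,DM2}. The paper \cite{DM1} closes by asking about the convergence of determinants. For towers, the corresponding question is L\"uck's determinant approximation conjecture \cite[Question 13.52]{Lu2}, \cite{Lu4}. It holds for virtually cyclic groups \cite{Sc}, and along the subgroups $N\Z^d\subset\Z^d$ \cite{Di}. Kammeyer \cite{Ka} has recently shown that it fails for the Heisenberg group. In this paper we bound the possible failure for all amenable groups, and we establish convergence for a family of groups of exponential growth.

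Let $M$ be a closed connected oriented Riemannian $n$-manifold and $\Gamma\to\widehat M\to M$ a connected Galois covering, with $\Gamma$ infinite and amenable. A \emph{chain} is a decreasing sequence of normal subgroups $\Gamma_k$ of finite index $N_k$ with trivial intersection. The manifolds $M_k=\widehat M/\Gamma_k$ form the associated \emph{tower}.

Let $\Delta_j^c$ denote the Laplacian on coexact $j$-forms. We write $D_j(M_k)$ for the logarithm of its zeta-regularized determinant, and $D_j(\widehat M)$ for the $L^2$ analogue. The logarithmic determinant of the full Laplacian on $j$-forms is $D_j+D_{j-1}$, and the logarithm of the analytic torsion is $\frac12\sum_j(-1)^jD_j$.

Let $h(\mathcal M)\in[0,\infty]$ denote the entropy of the action of $\Gamma$ on the Pontryagin dual of a $\Z\Gamma$-module $\mathcal M$. For a finite set $\Phi\subset H^j_c(\widehat M;\Z)$, let $H_j^\Phi\subset H_j(\widehat M;\Z)$ consist of the classes annihilated by all translates of $\Phi$. Put
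$$
h_j=\inf_\Phi h(H_j^\Phi)\ \le\ h\big(H_j(\widehat M;\Z)\big).
$$

\begin{theorem}\label{thm:A}
For every amenable covering, every tower and every $j$,
$$
\limsup_{k\to\infty}\frac{D_j(M_k)}{N_k}\le D_j(\widehat M)
$$
and
$$
\liminf_{k\to\infty}\frac{D_j(M_k)-2\log|\tors H_j(M_k;\Z)|}{N_k}\ \ge\ D_j(\widehat M)-2h_j .
$$
In particular, $D_j(M_k)/N_k\to D_j(\widehat M)$ whenever $h_j=0$.
\end{theorem}

The first inequality is of a familiar kind. The content of the theorem is the second, which needs no spectral gap and no Diophantine input. Its version for matrices is Theorem \ref{thm:entropy}.

When the entropy is positive, convergence depends on the group and on the chain. Let $J$ be a finite abelian group and $J\wr\Z$ the corresponding lamplighter group. A \emph{standard chain} consists of the kernels of $J\wr\Z\to J\wr(\Z/n_k)$, where $n_1\mid n_2\mid\cdots$ and $n_k\to\infty$.

\begin{theorem}\label{thm:B}
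Let $\Gamma=J\wr\Z$ and let $\{\Gamma_k\}$ be a standard chain.
\begin{itemize}
\item[a)] Let $A$ be any matrix over $\mathbb Q\Gamma$, and $A^{[k]}$ its image in the regular representation of $\Gamma/\Gamma_k$. Then
$$\lim_{k\to\infty}\frac{\log\detp A^{[k]}}{N_k}=\log\detG A .$$
Here $\detp$ is the product of the nonzero singular values, and $\detG$ is the Fuglede--Kadison determinant with the kernel omitted.
\item[b)] For every $\Gamma$-covering $\widehat M\to M$ and every $j$, one has $D_j(M_k)/N_k\to D_j(\widehat M)$. Hence the normalized analytic torsion of $M_k$ converges to the $L^2$ analytic torsion.
\end{itemize}
\end{theorem}

We turn to exhaustions. Recall from \cite{DM1} that an exhaustion of $\widehat M$ by smooth relatively compact domains $\Omega_k$ is \emph{regular} if the following hold: for each $\delta$, the $\delta$-neighbourhood of $\partial\Omega_k$ has volume $o(\vol\Omega_k)$; the second fundamental forms of the $\partial\Omega_k$ are uniformly bounded; and the boundaries have interior normal collars of a fixed width $\rho$. We say that it has \emph{bounded geometry} if each covariant derivative of the second fundamental forms is also uniformly bounded. The uniform smoothing used in \cite{DM1} produces such exhaustions. In this setting put $N_k=\vol\Omega_k/\vol M$.

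\begin{theorem}\label{thm:C}
Let $\{\Omega_k\}$ be a regular exhaustion of bounded geometry of an amenable covering, with absolute or relative boundary conditions.
\begin{itemize}
\item[a)] For $\lambda>0$, the normalized zeta functions of $\Delta_j+\lambda$ on $\Omega_k$ converge to the $L^2$ zeta function, uniformly near $s=0$.
\item[b)] For every $j$, $D_j(\Omega_k)/N_k\to D_j(\widehat M)$. Hence the normalized analytic torsion of $\Omega_k$ converges to the $L^2$ analytic torsion.
\end{itemize}
\end{theorem}

Part a) is the question of \cite{DM1}, for these exhaustions. Part b) is the harder case $\lambda=0$.

\medskip
\noindent{\bf Remarks.} The closest earlier work is that of Li and Thom \cite{LT}. They prove F\o lner convergence of determinants for injective matrices, and they express the $L^2$ torsion of an $L^2$-acyclic complex through entropies. Boundary operators have kernels, and the determinant of \cite{LT} is zero for such matrices. See also \cite{MY} for spectral density functions along exhaustions.

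Theorem \ref{thm:A} bounds the growth of torsion homology by $h_j$. Bounds of this type were proved for $\Gamma=\Z^d$ by L\^e \cite{Le}, and for $H_j(\widehat M;\Z)=0$ by Kar, Kropholler and Nikolov \cite{KKN}. L\"uck \cite{Lu3} treated torsion invariants of aspherical manifolds whose group has an infinite elementary amenable normal subgroup.

We do not settle the conjecture for arbitrary chains in $\Z^d$, nor for the non-standard chains in $J\wr\Z$.

\medskip
Section 1 collects preliminary material. Section 2 contains the basic estimate on F\o lner sets. Sections 3 and 4 pass from F\o lner sets to finite quotients, first for all amenable groups and then for lamplighter groups. In section 5 we transfer these results to differential forms. Section 6 gives corollaries and shows that the entropy bound is sharp.

\section{Determinants, lattices and entropy}

Give $\Gamma$ a left invariant word metric. F\o lner sets are taken with respect to this metric, and $\lim_F$ denotes the limit as $F$ becomes more and more invariant.

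We regard a matrix over $\Z\Gamma$ as an equivariant map $A:\Z[X]\to\Z[Y]$, where $X=\Gamma\times I$ and $Y=\Gamma\times I'$ with $I,I'$ finite. It moves supports by at most some distance $R$, and its $\ell^2$ norm is at most some $K\ge1$. For a finite set $S\subset X$, let $A_S$ be the matrix formed by the columns in $S$, with all rows retained. Put $X_F=F\times I$, $Y_F=F\times I'$ and $A_F=A_{X_F}$.

For a finite matrix $B$, let $\nu(B,\lambda)$ be the number of singular values in $(0,\lambda]$. Let $s(B)$ be the least nonzero singular value, with $s(0)=\infty$. Put
$$
\Xi_\eta(B)=\sum_{0<\sigma<\eta}\log\frac\eta\sigma=\int_0^\eta\nu(B,\lambda)\frac{d\lambda}{\lambda}.
$$

Let $(A_k,N_k)$ be either $(A_{F_k},|F_k|)$ for a F\o lner sequence, or $(A^{[k]},[\Gamma:\Gamma_k])$ for a chain. The normalized distributions of singular values converge weakly to the spectral measure of $|A|$. Moreover, $\rk A_k/N_k$ converges to the von Neumann rank $\rk_\Gamma A$, and $\detG A\ge1$ \cite{Lu1,DM2,El,Lu2}. Since $\log\detp B+\Xi_\eta(B)=\sum_{\sigma>0}\log\max(\sigma,\eta)$, it follows that
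\begin{equation}\label{defect}
\lim_{\eta\to0}\limsup_{k\to\infty}
\Big|\frac{\log\detp A_k+\Xi_\eta(A_k)}{N_k}-\log\detG A\Big|=0 .
\end{equation}

We use the following facts about amenable groups.
\begin{itemize}
\item[a)] \emph{Subadditivity}, \cite{OW,KL}. If a function $\varphi\ge0$ on finite subsets of $\Gamma$ is translation invariant and $\varphi(F\cup F')\le\varphi(F)+\varphi(F')$, then $\lim_F\varphi(F)/|F|$ exists.
\item[b)] \emph{Tilings}, \cite{OW}. Given $R$ and $\eps$, there is a finite family $\mathcal T$ of finite sets containing the identity, as invariant as we please, with the following property. Every sufficiently invariant $F$ contains translates $g_iT_i$, $T_i\in\mathcal T$, which cover all but $\eps|F|$ points and whose $R$-neighbourhoods are pairwise disjoint and contained in $F$. One obtains these by trimming a quasi-tiling.
\item[c)] \emph{Transversals}, \cite{We}. Every chain has a F\o lner sequence of transversals. Thus the tilings in b) also exist in $\Gamma/\Gamma_k$ for large $k$.
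\item[d)] \emph{Peters' formula}, see \cite{LT}. For a countable module $\mathcal M$,
$$h(\mathcal M)=\sup_E\lim_F\frac1{|F|}\log\Big|\sum_{g\in F}gE\Big|,$$
where $E$ ranges over the nonempty finite subsets of $\mathcal M$.
\end{itemize}

For a lattice $L$ in a Euclidean space, $\vol L$ is its covolume in its span. Lattices of integer vectors satisfy $\vol L\ge1$ and $\vol(L+L')\le\vol L\cdot\vol L'$. For a rational matrix $B$ with column set $S$, write $\im B=B\Z^S$, and let $\ker B$ be the kernel in $\Z^S$ when its volume is taken. Then
\begin{equation}\label{detvol}
\detp B=\vol(\im B)\,\vol(\ker B).
\end{equation}
By the Cauchy--Binet formula, $(\detp B)^2=\sum_\beta\vol(B\Z^\beta)^2$, where $\beta$ runs over the maximal independent sets of columns. Hence
\begin{equation}\label{bases}
\vol(\ker B)^2=\sum_\beta\,[B\Z^S:B\Z^\beta]^2 .
\end{equation}

Finally, we count lattice points with Gaussian weights, as in \cite{Ba,Bo}. Put $\theta_t(U)=\sum_{v\in U}e^{-\pi\|v\|^2/t^2}$ and $\vartheta(t)=\theta_t(\Z)$. Poisson summation gives, for every vector $v$,
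\begin{equation}\label{poisson}
\theta_t(L)=\frac{t^{\rk L}}{\vol L}\,\theta_{1/t}(L^*),\qquad\theta_t(L+v)\le\theta_t(L).
\end{equation}
Let $L$ consist of integer vectors, and let $L'$ be the sublattice on which $m$ given coordinates vanish. Fixing the values of these coordinates and using the last inequality, we get
\begin{equation}\label{cut}
\theta_t(L)\le\vartheta(t)^m\,\theta_t(L').
\end{equation}

\section{Small singular values do not feel the boundary}

The function $F\mapsto\log\vol(\im A_F)$ is nonnegative, invariant and subadditive. So the limit
$$\iota(A)=\lim_F\frac{\log\vol(\im A_F)}{|F|}$$
exists. The existence of this limit is enough to exclude very small singular values.

\begin{theorem}[Main estimate]\label{thm:folner}
Let $\{F_k\}$ be a F\o lner sequence, and let $X_{F_k}\subset S_k\subset X_{F_k'}$ with $|F_k'|/|F_k|\to1$. Then
$$\lim_{\eta\to0}\limsup_{k\to\infty}\frac{\Xi_\eta(A_{S_k})}{|F_k|}=0 .$$
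\end{theorem}

\begin{proof}
Fix $\eps>0$, take $k$ large and drop it from the notation. Adding a column multiplies the volume of the image by at most $K$, and $\{F'_k\}$ is a F\o lner sequence. So $L=\im A_S$ satisfies $\log\vol L\ge(\iota(A)-\eps)|F|$.

Tile $F$ using a family $\mathcal T$ with $\log\vol(\im A_T)\le(\iota(A)+\eps)|T|$ for all $T\in\mathcal T$. Let $S'\subset S$ be the set of columns over the tiles. Different tiles have orthogonal images. Hence
$$\log\vol(\im A_{S'})\le(\iota(A)+\eps)|F|,\qquad s(A_{S'})\ge s_0,$$
where $s_0\in(0,1]$ depends only on $A$ and $\mathcal T$.

Let $W$ be the span of $\im A_{S'}$, let $P$ be the orthogonal projection onto $W^\perp$, and put $B=PA_{S\setminus S'}$. By \eqref{detvol},
$$\vol L=\vol(L\cap W)\vol(PL)\le\vol(\im A_{S'})\,\detp B .$$
Thus $\log\detp B\ge-2\eps|F|$. The matrix $B$ has at most $2\eps|I||F|$ columns and norm at most $K$. Therefore
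\begin{equation}\label{XiB}
\Xi_1(B)\le2\eps(1+|I|\log K)|F| .
\end{equation}

We now compare $A_S$ with $B$, writing $^+$ for the pseudo-inverse. Let $y$ be in the range of $A_S$ and put $x=B^+Py$. Then $y-Ax\in W$, so it is the image of a vector supported on $S'$ of norm at most $s_0^{-1}(\|y\|+K\|x\|)$. Hence
$$\|A_S^+y\|\le s_0^{-1}\|y\|+(1+K/s_0)\|B^+Py\| .$$
Let $\lambda\le s_0/2$ and $C=2(1+K/s_0)$. There is a subspace of dimension $\nu(A_S,\lambda)$ in the range of $A_S$ on which $\|A_S^+y\|\ge\|y\|/\lambda$. On it we have $\|B^+Py\|\ge\|y\|/(C\lambda)$, and in particular $P$ is injective there. The min-max principle gives $\nu(A_S,\lambda)\le\nu(B,C\lambda)$.

So $\Xi_\eta(A_S)\le\Xi_1(B)$ for all $\eta\le1/C$, a range which does not depend on $k$. Since $\eps$ is arbitrary, the theorem follows from \eqref{XiB}.
\end{proof}

Together with \eqref{defect} and \eqref{detvol}, this gives the following.

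\begin{cor}\label{cor:sum}
The limit $\kappa(A)=\lim_F|F|^{-1}\log\vol(\ker A_F)$ exists, and $\log\detG A=\iota(A)+\kappa(A)$.
\end{cor}

\section{Finite quotients and entropy}

In this section $\{\Gamma_k\}$ is an arbitrary chain.

\begin{theorem}\label{thm:entropy}
Let $A,A'$ be matrices over $\Z\Gamma$ with $A'A=0$, and let $\mathcal M=\ker A'/\im A$. Then
$$
\liminf_{k\to\infty}\frac{\log\detp A^{[k]}-\log|\tors\coker A^{[k]}|}{N_k}\ \ge\ \log\detG A-h(\mathcal M).
$$
\end{theorem}

Let $L_k$ be the lattice of all integer vectors in the span of $\im A^{[k]}$. By \eqref{detvol},
$$\detp A^{[k]}=|\tors\coker A^{[k]}|\cdot\vol L_k\cdot\vol(\ker A^{[k]}).$$
So the theorem follows from Corollary \ref{cor:sum} and the next two lemmas. In all tilings we take $R$ to bound the propagation of both $A$ and $A'$.

\begin{lemma}
$\liminf_kN_k^{-1}\log\vol(\ker A^{[k]})\ge\kappa(A)$.
\end{lemma}

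\begin{proof}
Tile $\Gamma/\Gamma_k$ and write $B=A^{[k]}$. The columns over the $i$-th tile form a copy of $A_{T_i}$, and different tiles have orthogonal images.

Choose a maximal independent set $\beta_i$ of columns over each tile. Extend $\bigcup\beta_i$ to a maximal independent set $\beta$ of columns of $B$. Then $\beta$ meets the $i$-th tile exactly in $\beta_i$, so different choices give different sets $\beta$. By independence, $B\Z^\beta$ meets $\bigoplus_i\im A_{T_i}$ in $\bigoplus_iB\Z^{\beta_i}$. Therefore
$$[\im B:B\Z^\beta]\ge\prod_i\,[\im A_{T_i}:B\Z^{\beta_i}].$$
Square and sum over all choices. By \eqref{bases}, $\vol(\ker B)\ge\prod_i\vol(\ker A_{T_i})$. The tiles can be taken arbitrarily invariant and covering almost everything, which gives the lemma.
\end{proof}

\begin{lemma}
$\liminf_kN_k^{-1}\log\vol L_k\ge\iota(A)-h(\mathcal M)$.
\end{lemma}

\begin{proof}
Fix $t>0$. For a submodule $\mathcal N\subset\Z[Y]$, put $\mathcal N(F)=\mathcal N\cap\Z[Y_F]$. The function
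$$F\mapsto|Y_F|\log\vartheta(t)-\log\theta_t(\mathcal N(F))$$
is nonnegative and monotone by \eqref{cut}, and it is subadditive on disjoint sets. So it is subadditive, and $\Theta(\mathcal N)=\lim_F|F|^{-1}\log\theta_t(\mathcal N(F))$ exists. Write $\mathcal Z=\ker A'$ and $\mathcal B=\im A$. We claim that
\begin{align}
\limsup_kN_k^{-1}\log\theta_t(L_k)&\le\Theta(\mathcal Z),\label{t1}\\
\Theta(\mathcal Z)&\le\Theta(\mathcal B)+h(\mathcal M),\label{t2}\\
\Theta(\mathcal B)&\le\rk_\Gamma A\cdot\log t-\iota(A)+|I|\log\vartheta(K/t).\label{t3}
\end{align}

To prove \eqref{t1}, tile $\Gamma/\Gamma_k$. The lattice $L_k$ is annihilated by $A'^{[k]}$. The $R$-neighbourhoods of the tiles are disjoint, so a vector of $L_k$ that vanishes off the tiles is a sum of translates of elements of the lattices $\mathcal Z(T_i)$. By \eqref{cut},
$$\theta_t(L_k)\le\vartheta(t)^{\eps|I'|N_k}\prod_i\theta_t(\mathcal Z(T_i)),$$
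and \eqref{t1} follows.

For the other two inequalities, let $\mathcal N$ be $\mathcal Z$ or $\mathcal B$. Choose $\mathcal T$ and nonempty finite sets $U_T\subset\mathcal N(T)$ with $\log\theta_t(U_T)\ge(\Theta(\mathcal N)-\eps)|T|$. For a tiled set $F$, put $U=\sum_ig_iU_{T_i}\subset\mathcal N(F)$. Then
\begin{equation}\label{U}
\log\theta_t(U)\ge\big((1-\eps)\Theta(\mathcal N)-\eps\big)|F| .
\end{equation}

Take $\mathcal N=\mathcal Z$, and let $E\subset\mathcal M$ consist of $0$ and the images of the sets $U_T$. The image of $U$ in $\mathcal M$ lies in $\sum_{g\in F}gE$, and each fibre lies in a coset of $\mathcal B(F)$. By \eqref{poisson},
$$\theta_t(U)\le\Big|\sum_{g\in F}gE\Big|\;\theta_t(\mathcal B(F)).$$
With \eqref{U} and Peters' formula, this gives \eqref{t2}.

Take $\mathcal N=\mathcal B$. Since the sets $U_T$ are finite, $U$ is contained in $L=\im A_{F^+}$, where $F^+$ is a neighbourhood of $F$ of fixed radius. The transpose of $A_{F^+}$ embeds $L^*$ into $\Z[X_{F^+}]$ with norm at most $K$. Hence $\theta_{1/t}(L^*)\le\vartheta(K/t)^{|I||F^+|}$. Now \eqref{U} and \eqref{poisson} give \eqref{t3}.

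Finally, $\theta_t(L_k)\ge t^{\rk A^{[k]}}/\vol L_k$ by \eqref{poisson}. The three inequalities therefore yield
$$\liminf_kN_k^{-1}\log\vol L_k\ge\iota(A)-h(\mathcal M)-|I|\log\vartheta(K/t).$$
The last term tends to $0$ as $t\to\infty$.
\end{proof}

\section{Finite quotients of lamplighter groups}

In this section $\Gamma=J\wr\Z$, with $t$ a generator of $\Z$, and $N$ runs through the numbers $n_k$. We prove Theorem \ref{thm:B} a).

\subsection*{Random difference equations}
Since the normalized ranks converge, we may assume that $A$ is integral. By \eqref{defect}, we must show that
\begin{equation}\label{goal}
\lim_{\eta\to0}\limsup_{k\to\infty}\Xi_\eta(A^{[k]})/N_k=0.
\end{equation}
This property is not affected by adding an identity block to $A$, or by multiplying it by matrices invertible over $\Z\Gamma$. By Higman's linearization we may thus assume $A=B_0+B_1t+B_2t^{-1}$, with $B_0$ over $\Z J$ and $B_1,B_2$ over $\Z$. This is a Schur complement of $\left(\begin{smallmatrix}B_0+B_1t&B_2\\-1&t\end{smallmatrix}\right)$. So we may assume $A=E+E't$, with $E$ over $\Z J$ and $E'$ over $\Z$.

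Let $\omega=\omega_1\cdots\omega_N$ be a uniformly random word in the characters of $J$. Let $V=\C^d$ be the space on which $E$ and $E'$ act. Define
$$P_\omega(y_1,\dots,y_{N+1})=\big(E(\omega_i)y_i+E'y_{i+1}\big)_{1\le i\le N},\qquad y_i\in V.$$
Let $P^0_\omega$ be its restriction to $y_1=y_{N+1}=0$. Let $P_\omega^{\rm per}$ be the operator on $V^N$ obtained by setting $y_{N+1}=y_1$.

Under the Fourier transform on $J^N$, the matrix $A^{[k]}$ becomes $\bigoplus_\omega P_\omega^{\rm per}$. In the same way, $\bigoplus_\omega P_\omega^*=(A^*)_F$ and $\bigoplus_\omega P^0_\omega=A_{F'}$, for the F\o lner sets $F=J^{[1,N]}\{t,\dots,t^N\}$ and $F'=J^{[1,N]}\{t^2,\dots,t^N\}$. Theorem \ref{thm:folner} gives
\begin{equation}\label{open}
\lim_{\eta\to0}\limsup_{N\to\infty}\tfrac1N\,\mathbb E\big[\Xi_\eta(P_\omega)+\Xi_\eta(P^0_\omega)\big]=0 .
\end{equation}
By Markov's inequality, for every $\eps>0$,
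\begin{equation}\label{open2}
\Prob\big(s(P_\omega)\ge e^{-\eps N}\text{ and }s(P^0_\omega)\ge e^{-\eps N}\big)\to1 .
\end{equation}

\begin{proposition}\label{prop:per}
For every $\eps>0$, $\Prob\big(s(P_\omega^{\rm per})<e^{-\eps N}\big)\to0$.
\end{proposition}

Let us first see that this implies \eqref{goal}. Restriction to a subspace of codimension $d$ gives $\nu(P^{\rm per}_\omega,\lambda)\le\nu(P_\omega,\lambda)+d$. So for $\eta\le1$,
$$\Xi_\eta(P_\omega^{\rm per})\le\Xi_\eta(P_\omega)+d\log^+\big(1/s(P_\omega^{\rm per})\big).$$
Also, $s(P^{\rm per}_\omega)\ge C^{-N}$ for all $\omega$. This is Liouville's estimate: a nonzero minor is an integer of a fixed number field, and all its conjugates are at most exponentially large. Taking expectations and using \eqref{open} and the proposition, we obtain \eqref{goal}. It remains to prove the proposition.

\subsection*{Transfer matrices}
For a word $\beta$, let $\mathcal R(\beta)\subset V\times V$ be the space of end values of the solutions of $P_\beta y=0$. Concatenation of words corresponds to composition of these linear relations. Let $V_-,V_+$ be the two projections of $\mathcal R(\beta)$, and put
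$$W_-=\{x:(x,0)\in\mathcal R(\beta)\},\qquad W_+=\{x:(0,x)\in\mathcal R(\beta)\}.$$
The relation induces an isomorphism $V_-/W_-\to V_+/W_+$. We call the dimension of these spaces the rank of $\beta$. Extending $\beta$ to the right can only decrease $V_-$ and increase $W_-$. The same holds for $V_+$ and $W_+$ under extension to the left.

Fix a word $w$ of minimal rank $r$. After extending it, we may assume that its length is one of the $n_k$. From now on a \emph{letter} means a word of this length, and lengths are counted in letters. This only rescales $\eps$.

Let $\Sigma_m$ be the set of words of length $m$ that begin and end with the letter $w$, and put $\Sigma=\bigcup_{m\ge1}\Sigma_m$. By minimality, all words in $\Sigma$ have the same spaces $V_\pm,W_\pm$. Comparing $w$ with $ww$ shows that
$$V_\pm=(V_+\cap V_-)+W_\pm,\qquad V_+\cap W_-=V_-\cap W_+=W_+\cap W_- .$$
Let $V'$ be a complement of $W_+\cap W_-$ in $V_+\cap V_-$, defined over $\Qb$. Then $V_\pm=V'\oplus W_\pm$ and $V'\cap(W_-+W_+)=0$. So for $\beta\in\Sigma$,
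\begin{equation}\label{graph}
\mathcal R(\beta)=\operatorname{graph}T(\beta)\oplus(W_-\times W_+),\qquad T(\beta)\in GL(V').
\end{equation}
We have $T(\beta\beta')=T(\beta')T(\beta)$. Liouville's estimate gives $\|T(\beta)^{\pm1}\|\le C^m$ for $\beta\in\Sigma_m$. If $r=0$, the next two lemmas are not needed.

Put $a=T(w)$ and $X_m=a^{-m}T(\Sigma_m)$. These sets increase with $m$ and contain $1$, and $(a^{-m}X_la^m)X_m\subset X_{l+m}$. Let $H$ be the Zariski closure of their union in $GL(V')$. Then $a^{-1}Ha\subset H$, and equality follows from the descending chain condition. Hence $HH\subset H$, so $H$ is a group. Let $G$ be the algebraic group generated by $a$ and $H$. Both groups are defined over $\Qb$, the subgroup $H$ is normal, and $G/H$ is commutative. A superscript $0$ will denote the identity component.

Let $\mathcal P$ be the space of polynomials of degree at most $r$ on $\operatorname{End}V'$. Call a finite subset $U$ of an algebraic set $\mathcal Y$ \emph{determining} if every $\varphi\in\mathcal P$ that vanishes on $U$ vanishes on $\mathcal Y$. In that case
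\begin{equation}\label{interp}
|\varphi(y)|\le C(1+\|y\|)^r\max_U|\varphi|\qquad(\varphi\in\mathcal P,\ y\in\mathcal Y).
\end{equation}
We use the same notion for subspaces of $V'$. Fix a determining set $U\subset H^0$.

The first lemma says that a random factor of bounded length acts like a generic element of $H^0$. Its proof adapts an argument of Furstenberg \cite{Fu}.

\begin{lemma}\label{lem:escape}
For every $\gamma>0$ there are $m,l$ and $\delta>0$ with the following property. If $g$ is a product of $l$ independent matrices $T(\beta)$, with $\beta$ uniform in $\Sigma_m$, then for every $\varphi\in\mathcal P$,
$$\Prob\Big(|\varphi(g)|<\delta\max_{u\in U}|\varphi(gu)|\Big)\le\gamma .$$
\end{lemma}

\begin{proof}
The group $G$ acts on $\mathcal P^*$ so that $gv$ is evaluation at $g$, where $v$ is evaluation at $1$. Let $\mathcal V$ be the span of $H^0v$, and let $e_0=\dim\mathcal V$.

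Fix an integer $q$. The subspaces $L\subset\mathcal P^*$ having fewer than $q$ distinct translates $x^{-1}L$, $x\in X_m$, form a Zariski closed set. These sets decrease with $m$, so they stabilize. A subspace lying in all of them has a finite $H$-orbit, and is therefore $H^0$-invariant. Since $a$ normalizes $H^0$, we can thus choose $m$ so that every subspace which is not $H^0$-invariant has at least $q$ distinct translates $T(\beta)^{-1}L$, $\beta\in\Sigma_m$.

Write $g_l$ for the product of $l$ factors. The numbers $\sup_{\dim L\le e}\Prob(g_lv\in L)$ decrease with $l$ to a limit $p(e)$, and $p(0)=0$. Suppose that $0<e<e_0$ and $p(e)>0$. Choose subspaces $L_l$ of dimension at most $e$ with $\Prob(g_{l+1}v\in L_l)\to p(e)$. This probability is the average over $\beta\in\Sigma_m$ of $\Prob(g_lv\in T(\beta)^{-1}L_l)$, so each of these terms also tends to $p(e)$.

For large $l$, the subspace $L_l$ contains a vector $gv$, whose $H^0$-orbit spans a space of dimension $e_0$. So $L_l$ is not $H^0$-invariant. Its distinct translates meet in dimension less than $e$. By inclusion-exclusion, $q'p(e)-q'^2p(e-1)\le1$ for every $q'\le q$. If $q$ was chosen large enough, induction on $e$ gives $p(e_0-1)<\gamma/[H:H^0]$.

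Fix $l$ such that $\Prob(g_lv\in L)<\gamma/[H:H^0]$ whenever $\dim L<e_0$. The matrix $g=g_l$ takes finitely many values, and these lie in at most $[H:H^0]$ cosets of $H^0$. On a given coset the space $g\mathcal V$ is constant. If $\varphi$ vanishes on this space, the coset contributes nothing. Otherwise normalize the restriction of $\varphi$ to it. By compactness of the unit sphere there is a $\delta$, independent of $\varphi$, for which the coset contributes at most $\gamma/[H:H^0]$.
\end{proof}

The second lemma estimates the generic size of the minors of $1-T$. It uses the theorem of Evertse and of van der Poorten and Schlickewei on the growth of linear recurrences \cite{Ev}, \cite[Chapter 2]{EPSW}, in the following form.
\begin{quote}
$(*)$ Let $u(m)=\sum_ip_i(m)\alpha_i^m$, with $p_i\in\Qb[x]$, $\alpha_i\in\Qb$ and $|\alpha_i|=1$. For each $\eps>0$ and all large $m$, either $u(m)=0$ or $|u(m)|\ge e^{-\eps m}$.
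\end{quote}
The theorem is usually stated for nondegenerate recurrences with a root of modulus greater than $1$. One reduces to that case by splitting $m$ into residue classes and multiplying by the $m$-th power of an integer.

\begin{lemma}\label{lem:minors}
There is $\chi\ge0$ such that, for every $\eps>0$, all but a proportion $o(1)$ of the words $\beta\in\Sigma_m$ have the following property as $m\to\infty$. Put $T=T(\beta)$, and let $\varrho$ be the maximal rank of $1-x$ for $x\in TH^0$. Then
$$\max_i\|\wedge^iT\|\le e^{(\chi+\eps)m},\qquad\max_{u\in U}\|\wedge^\varrho(1-Tu)\|\ge e^{(\chi-\eps)m}.$$
\end{lemma}

\begin{proof}
It suffices to prove this for small $\eps$, with $C\eps$ in place of $\eps$ in the conclusion.

\emph{Step 1: a normal form.} Consider bi-infinite sequences of independent uniform letters, and the first return map of the shift to the set $\{\omega_0=\omega_1=w\}$. The blocks between successive returns are independent, identically distributed elements of $\Sigma$ of finite expected length. So the theorem of Oseledets \cite{Os} applies to the cocycle $T$. Let $\Lambda(\omega)$ be the operator that acts on each Oseledets space by its exponent, measured per letter.

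We have $\Lambda(\omega)\in\Lie G$. Indeed, by Chevalley's theorem $G$ is the stabilizer of a line in a tensor representation. By the ergodic theorem this line lies in a single Oseledets space, so $\Lambda(\omega)$ preserves it.

Thus $\Lambda(\omega)$ is $G^0$-conjugate into the Lie algebra of a fixed maximal torus defined over $\Qb$. Its eigenvalues are fixed, so its $G^0$-conjugacy class $c(\omega)$ takes finitely many values. We claim that $c$ is constant. Let two random sequences have the same future blocks and independent past blocks. After many returns their classes agree with probability close to $1$, because $c$ can be approximated by a function of finitely many blocks. These classes are obtained from the initial ones by the same element of $G$. So the initial classes agree, and $c$ depends only on the future. In the same way it depends only on the past, which proves the claim.

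Choose $\Lambda$ in this class with eigenspaces $V_\lambda$ defined over $\Qb$. Let $Z$ be its centralizer in $G$, and put $Z_1=Z\cap H$. Since $G/H$ is commutative, $[\Lambda,\Lie G]\subset\Lie H$, and hence $G^0=H^0Z^0$. So $\Lambda(\omega)$ is conjugate to $\Lambda$ by a measurable function with values in $H^0$.

The event that $0$ and $m$ are both return times has probability bounded away from $0$. Given this event, $\omega_1\cdots\omega_m$ is uniform in $\Sigma_m$. Therefore all but a proportion $o(1)$ of the words in $\Sigma_m$ satisfy
\begin{equation}\label{kak}
\begin{gathered}
T=k_1zk_2,\qquad k_1,k_2\in H^0,\quad z\in Z\cap a^mH,\\
\|k_i^{\pm1}\|\le e^{\eps m},\qquad\|z^{\pm1}|_{V_\lambda}\|\le e^{(\pm\lambda+\eps)m}.
\end{gathered}
\end{equation}
The first inequality of the lemma follows, with $\chi=\sum_{\lambda>0}\lambda\dim V_\lambda$.

\emph{Step 2: the exponent zero.} A bar will denote restriction to $V_0=\ker\Lambda$. By \eqref{kak} for two consecutive values of $m$, the set $Z\cap aH$ is nonempty. Let $b$ be the restriction to $V_0$ of a $\Qb$-point of it. Then $\bar z\in b^m\bar Z_1$.

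We may assume that all eigenvalues of $b$ have modulus $1$. To see this, take a rational representation of $\bar Z$ with kernel $\bar Z_1$. In it $b^{\pm m}$ and $\bar z^{\pm1}$ have the same image. Since \eqref{kak} holds for every $\eps$, the image of $b$ has eigenvalues of modulus $1$. Let $|b|$ act on each generalized eigenspace of $b$ by the modulus of the eigenvalue. It has algebraic entries and lies in the algebraic group generated by $b$, and by what was just said it lies in $\bar Z_1$. Replace $b$ by $b|b|^{-1}$.

Now $\bar z=b^mx$, with $x\in\bar Z_1$ and $\|x^{\pm1}\|\le e^{2\eps m}$. Let $\varrho_0$ be the maximal rank of $1-\bar z\bar y$ for $y\in Z_1^0$. Fix a determining set of $\Qb$-points in each component of $\bar Z_1$. For one of these points $x'\in x\bar Z_1^0$, some minor of $1-b^mx'$ of size $\varrho_0$ is nonzero. Only finitely many sequences in $m$ arise in this way. By $(*)$, this minor has modulus at least $e^{-\eps m}$ for large $m$.

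Apply \eqref{interp} on $\bar Z_1^0$ at the point $x^{-1}x'$. We find $y$, in a fixed finite subset of $Z_1^0$, such that $\|\wedge^{\varrho_0}(1-\bar z\bar y)\|\ge e^{-C\eps m}$. For $\lambda\ne0$, the eigenvalues of $zy$ on $V_\lambda$ have modulus $e^{(\lambda+O(\eps))m}$. So, with $\varrho'=r-\dim V_0+\varrho_0$,
\begin{equation}\label{large}
\|\wedge^{\varrho'}(1-zy)\|\ge e^{(\chi-C\eps)m}.
\end{equation}

\emph{Step 3: the rank.} We have $\rk(1-x)\le\varrho'$ for all $x\in zZ_1^0$. Consider the map
$$H^0\times Z_1^0\to zH^0,\qquad(h,y)\mapsto hzyh^{-1}.$$
Its differential at $(1,1)$ has image $(\operatorname{Ad}z^{-1}-1)\Lie H+\Lie Z_1$. By \eqref{kak}, $\operatorname{Ad}z$ has no eigenvalue $1$ on an eigenspace of $\operatorname{ad}\Lambda$ with nonzero eigenvalue. So the differential is onto, and the map is dominant. Hence the bound on the rank holds on $zH^0=TH^0$, and $\varrho=\varrho'$.

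Finally, $1-zy$ is conjugate by $k_1$ to $1-Th$, where $h=k_2^{-1}yk_1^{-1}\in H^0$ has norm at most $Ce^{2\eps m}$. The second inequality of the lemma follows from \eqref{large} and \eqref{interp}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:per}]
Let $\mathcal B$ be the event $s(P^{\rm per}_\omega)<e^{-6\eps N}$. Fix $\gamma>0$, and take $m,l,\delta$ from Lemma \ref{lem:escape}. Let $\mathcal E$ be the event that $\omega=\beta_1\cdots\beta_l\beta'$ with $\beta_i\in\Sigma_m$ and $\beta'\in\Sigma$.

The event $\mathcal E$ prescribes certain letters in a cyclic window of fixed length, so its probability $p>0$ is independent of large $N$. By the law of large numbers, the proportion of cyclic rotations of $\omega$ that lie in $\mathcal E$ tends to $p$ in mean. Since $\mathcal B$ is invariant under rotation,
$$\Prob(\mathcal B)=\Prob(\mathcal B\mid\mathcal E)+o(1).$$

Condition on $\mathcal E$. Then $T=T(\omega)=T(\beta')g$, where $g$ is as in Lemma \ref{lem:escape} and is independent of $\beta'$. Apply that lemma to the at most $4^r$ minors of $1-T(\beta')x$, viewed as polynomials in $x$, and combine it with Lemma \ref{lem:minors}. Outside an event of probability $4^r\gamma+o(1)$, the matrix $1-T$ has rank $\varrho$ and $\|\wedge^\varrho(1-T)\|\ge c\,\delta\,e^{(\chi-\eps)N}$. If $\varrho>0$, we also have
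$$\|\wedge^{\varrho-1}(1-T)\|\le C\max_i\|\wedge^iT\|\le Ce^{(\chi+\eps)N}.$$
Thus $s(1-T)\ge e^{-3\eps N}$ for large $N$. We may assume that the bounds in \eqref{open2} hold too.

Let $y$ satisfy $y_1=y_{N+1}$, and put $\tau=\|P_\omega y\|$. There is $y'\in\ker P_\omega$ with $\|y-y'\|\le e^{\eps N}\tau$, and so $\|y_1'-y_{N+1}'\|\le2e^{\eps N}\tau$. By \eqref{graph}, the map $(x,x')\mapsto x-x'$ on $\mathcal R(\omega)$ is the direct sum of $(v,Tv)\mapsto(1-T)v$ and a fixed linear map. Since $Tv=v-(1-T)v$, there is $(x,x')\in\mathcal R(\omega)$ of norm at most $Ce^{4\eps N}\tau$ with $x-x'=y_1'-y'_{N+1}$.

The vector $P_\omega(x,0,\dots,0,x')$ lies in the range of $P^0_\omega$. So $(x,x')$ extends to some $y''\in\ker P_\omega$ of norm at most $Ce^{5\eps N}\tau$. Then $y'-y''$ is a periodic solution within distance $Ce^{5\eps N}\tau$ of $y$. For large $N$, this means that $\mathcal B$ does not occur.

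Hence $\limsup\Prob(\mathcal B)\le4^r\gamma$. Since $\gamma$ and $\eps$ are arbitrary, the proposition follows.
\end{proof}

\section{Proofs of the main theorems}

In this section $\Omega_k$ denotes either $M_k$ or the $k$-th domain of a regular exhaustion of bounded geometry. The Hodge star exchanges relative and absolute boundary conditions, so we consider only the latter. Then $\Delta_j^c$ acts on the orthogonal complement of all closed $L^2$ forms. Let $\nu_k(\lambda)$ be the number of its eigenvalues in $(0,\lambda^2]$, and put $\Xi^{\rm an}_{\eta,k}=\int_0^\eta\nu_k(\lambda)\,d\lambda/\lambda$.

Decrease $\rho$ so that the collar maps are uniformly bi-Lipschitz. Fix a smooth triangulation of $M$ of mesh less than $\rho/10$, and let $A=\partial_{j+1}$ be the boundary operator of its lift to $\widehat M$. Let $\Omega_k^s$ be the set of points of $\Omega_k$ at distance at least $s$ from the boundary. Let $P_k$ be the subcomplex generated by the simplices that meet $\Omega_k^{\rho/2}$, and let $A_k$ be its boundary operator $\partial_{j+1}$. For a tower, $\rho$ is any small number, $P_k=M_k$ and $A_k=A^{[k]}$.

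The next lemma is a uniform, one-sided version of the comparison theorems of \cite{D,GS}.

\begin{lemma}\label{lem:compare}
There is a constant $C$, independent of $k$, such that $\nu_k(\lambda)\le\nu(A_k,C\lambda)$ for $\lambda\le1/C$.
\end{lemma}

\begin{proof}
All bounds in this proof are independent of $k$. Choose an even Schwartz function $\phi$ with $\phi(0)=1$ whose Fourier transform is supported in $[-\rho/10,\rho/10]$. On $\widehat M$, or on $M_k$, put
$$\mathcal S=\phi(\sqrt\Delta),\qquad\mathcal Q=d^*\,\frac{1-\phi(\sqrt\Delta)}{\Delta}.$$
These operators are bounded on $L^2$ and have propagation at most $\rho/10$, and $1-\mathcal S=d\mathcal Q+\mathcal Qd$. The operator $\mathcal S$ has a bounded smooth kernel.

Let $\mathcal I$ be integration over simplices, and let $\mathcal W$ be the Whitney map. Dupont's homotopy \cite[Chapter 2]{Du} satisfies $1-\mathcal W\mathcal I=d\mathcal D+\mathcal Dd$. It acts simplex by simplex, is compatible with faces, and is bounded in the supremum norm.

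Extend forms on $\Omega_k$ by zero. By finite propagation, $f=\mathcal I\mathcal S$ is a bounded map from forms on $\Omega_k$ to $\ell^2$ cochains on $P_k$ that commutes with $d$. For a smooth form $\alpha$ we have, on $\Omega_k^{\rho/2}$,
$$\alpha=\mathcal Wf\alpha+(\mathcal D\mathcal S+\mathcal Q)\,d\alpha+\text{an exact form}.$$

Pushing along the collar gives a uniformly bi-Lipschitz isotopy from the identity to a diffeomorphism $\psi:\Omega_k\to\Omega_k^{\rho/2}$. So $\alpha-\psi^*\alpha$ is a bounded operator applied to $d\alpha$, plus an exact form. Altogether,
$$\alpha=\psi^*\mathcal Wf\alpha+\mathcal K\,d\alpha+\text{a closed $L^2$ form},$$
with $\mathcal K$ bounded.

The bounded map $\psi^*\mathcal W$ sends cocycles to closed forms. So if $\alpha$ is orthogonal to the closed forms, then
$$\|\alpha\|\le C_1\operatorname{dist}(f\alpha,\ker d)+C_1\|d\alpha\|.$$
Let $\alpha$ lie in the span of the eigenforms counted by $\nu_k(\lambda)$, with $\lambda\le1/(2C_1)$. Then $\operatorname{dist}(f\alpha,\ker d)\ge\|\alpha\|/(2C_1)$, while $\|df\alpha\|\le C_2\lambda\|\alpha\|$. The coboundary of $P_k$ is the transpose of $A_k$. The lemma now follows from the min-max principle.
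\end{proof}

\begin{lemma}\label{lem:heat}
$\displaystyle\lim_{\eta\to0}\limsup_{k\to\infty}\Big|\frac{D_j(\Omega_k)+2\,\Xi^{\rm an}_{\eta,k}}{N_k}-D_j(\widehat M)\Big|=0$.
\end{lemma}

\begin{proof}
Put
$$\Psi_k(t)=\frac1{N_k}\Tr e^{-t\Delta_j^c}=\frac1{N_k}\sum_{i\le j}(-1)^{j-i}\big(\Tr e^{-t\Delta_i}-b^i(\Omega_k)\big),$$
and let $\Psi(t)$ be its $L^2$ analogue. Then
\begin{equation}\label{zeta}
\frac{D_j(\Omega_k)}{N_k}=-\frac d{ds}\Big|_{s=0}\frac1{\Gamma(s)}\int_0^1t^{s-1}\Psi_k(t)\,dt-\int_1^\infty\Psi_k(t)\frac{dt}t ,
\end{equation}
where $\Gamma(s)$ is Euler's function. The same formula with $\Psi$ defines $D_j(\widehat M)$, and its last integral converges by \cite{DM2}.

The normalized heat traces converge. For exhaustions this is \cite[Proposition 3.1]{DM1}, and for towers it is the usual consequence of finite propagation. The normalized Betti numbers converge by \cite{DM2,Lu1}. So $\Psi_k\to\Psi$ pointwise.

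The constants in the heat parametrix \cite{Gr} depend on finitely many derivatives of the metric in boundary charts and interior charts. By bounded geometry,
$$\Psi_k(t)=\sum_{i=0}^na_{i,k}\,t^{(i-n)/2}+O(t^{1/2})\qquad(0<t\le1),$$
uniformly in $k$. Evaluation at $n+1$ points shows that the $a_{i,k}$ are bounded. Any limit point of these coefficients gives an expansion of $\Psi$, so they converge to the coefficients of $\Psi$. By dominated convergence, the first term of \eqref{zeta} converges. So does the integral over $[1,\eta^{-2}]$, for each fixed $\eta$.

For the remaining part we use the estimate
$$\Big|\int_1^\infty e^{-ux}\frac{du}u-\log^+\frac1x\Big|\le Ce^{-x}\qquad(x>0).$$
It gives
$$\int_{\eta^{-2}}^\infty\Psi_k(t)\frac{dt}t=\frac{2\,\Xi^{\rm an}_{\eta,k}}{N_k}+O\big(\Psi_k(\eta^{-2})\big).$$
Both $\Psi(\eta^{-2})$ and $\int_{\eta^{-2}}^\infty\Psi\,dt/t$ tend to $0$ with $\eta$. This proves the lemma.
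\end{proof}

By Lemma \ref{lem:compare}, for small $\eta$,
\begin{equation}\label{XiXi}
0\le\Xi^{\rm an}_{\eta,k}\le\Xi_{C\eta}(A_k).
\end{equation}
For a tower, Lemma \ref{lem:heat} and \eqref{defect} therefore give
\begin{equation}\label{transfer}
-o(1)\ \le\ D_j(\widehat M)-\frac{D_j(M_k)}{N_k}\ \le\ 2\Big(\log\detG A-\frac{\log\detp A^{[k]}}{N_k}\Big)+o(1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The first inequality is the left half of \eqref{transfer}. For the second, represent a finite set $\Phi$ by finitely supported integral cocycles, and define
$$A'c=\Big(\partial_jc,\ \Big(\sum_{g\in\Gamma}\langle g\varphi,c\rangle\,g\Big)_{\varphi\in\Phi}\Big).$$
Then $A'A=0$ and $\ker A'/\im A=H_j^\Phi$. Also, $\tors\coker A^{[k]}=\tors H_j(M_k;\Z)$. Combine Theorem \ref{thm:entropy} with the right half of \eqref{transfer}, and take the infimum over $\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
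Part a) was proved in section 4. Part b) follows from it and \eqref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The set $S_k$ of $(j+1)$-simplices of $P_k$ contains all those lying in $\Omega_k$ outside a fixed neighbourhood of the boundary. By regularity, it satisfies the hypothesis of Theorem \ref{thm:folner}, with $|F_k|/N_k\to1$. Up to zero rows, $A_k=A_{S_k}$. Part b) now follows from that theorem, \eqref{XiXi} and Lemma \ref{lem:heat}.

The zeta function in part a), with the kernel omitted as in \cite{DM1}, is the sum over the degrees $j$ and $j-1$ of
$$\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-\lambda t}\,\Psi_k(t)\,dt.$$
The part over $(0,1]$ converges uniformly near $s=0$, by the uniform expansion in the proof of Lemma \ref{lem:heat}. So does the part over $[1,\infty)$, since $\Psi_k(t)\le\Psi_k(1)$ there.
\end{proof}

\section{Miscellaneous results on towers}

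We keep the assumptions of Theorem \ref{thm:A}. Comparing its two inequalities gives the following.

\begin{cor}
Along every tower,
$$\limsup_{k\to\infty}\frac{\log|\tors H_j(M_k;\Z)|}{N_k}\le h_j .$$
If this sequence converges to $h_j<\infty$, then $D_j(M_k)/N_k\to D_j(\widehat M)$.
\end{cor}

\begin{cor}
Let $\widehat M$ be the universal covering of $M$, with $\pi_1M$ infinite, amenable and residually finite. Suppose that $M$ is aspherical, or that $\dim M\le4$. Then along every tower, the normalized logarithmic determinants of the Laplacians converge to their $L^2$ counterparts in every degree.
\end{cor}

\begin{proof}
Peters' formula shows that the trivial module $\Z$ has entropy $0$, so $h_0=0$. If $M$ is aspherical, the other homology groups of $\widehat M$ vanish. In any case $H_1(\widehat M;\Z)=0$, so $h_1=0$. The operator $*d$ shows that $D_j=D_{n-1-j}$. So for $n\le4$, the degrees $0$ and $1$ suffice.
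\end{proof}

\noindent{\bf Example.} The entropy in Theorem \ref{thm:entropy} cannot be replaced by a smaller multiple of itself. Let $\Gamma$ be the Heisenberg group with its usual generators $a,b$. Let $A=1-2a+2b$ be Kammeyer's element, and take $A'=0$. Then $A$ is injective and $\detG A=2$ by \cite{Ka}, so $h(\mathcal M)=\log2$ by \cite{LT}.

Consider the congruence chain of levels $p^k$, with $p$ an odd prime. The element $a-b$ is nilpotent on the part of the regular representation where the centre acts by a faithful character. This observation of Boschheidgen is verified in \cite{Ka}, by a computation that uses only that the level is odd. That part has relative dimension $1-1/p$, and $\|A^{[k]}\|\le5$. Hence $N_k^{-1}\log\detp A^{[k]}\le(\log5)/p$. For large $p$, almost all of the entropy is lost.

\medskip
The proof of Theorem \ref{thm:B} uses the fact that every configuration of lamps occurs in a standard quotient. In other finite quotients of $J\wr\Z$, only the words of a cyclic code occur.

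\medskip
\noindent{\bf Question.} Does Theorem \ref{thm:B} hold for every chain in $J\wr\Z$?

\end{document}
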